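\documentclass{amsart}
\usepackage{amsthm, amssymb, amsfonts}
\usepackage[margin=1.0in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\DeclareMathOperator{\rdim}{rdim}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ol}{\overline}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Faithful representations of quotients of linear groups]{An exponential bound for faithful representations of quotients of linear groups}
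\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a closed subgroup of $\GL_n$ over a field of characteristic $0$, and let $N$ be a closed normal subgroup. We show that $G/N$ has a faithful representation of dimension at most $C^n$ over the same field, where $C$ is an absolute constant. For finite groups this replaces the factorial bound coming from Jordan's theorem, and it is the linear analogue of the Holt--Walton theorem on quotients of permutation groups. Exponential growth cannot be avoided. For connected groups over an algebraically closed field, we show that the worst case is $2^{n+O(\log n)}$.
\end{abstract}
\maketitle

\section{Introduction} \label{Sec1}

\subsection{Faithful representations of quotient groups} \label{Sub11}

We fix a field $k$ of characteristic $0$ and an algebraic closure $\ol k$. Algebraic groups are linear and need not be connected, and representations are algebraic and finite-dimensional. All implied constants are absolute. The \emph{representation dimension} $\rdim_k(G)$ of an algebraic group $G$ over $k$ is the least dimension of a faithful representation of $G$ over $k$.

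By a theorem of Chevalley \cite[Theorem 5.6]{Bor91}, the quotient of a closed subgroup $G\le\GL_n$ by a closed normal subgroup $N$ is again linear. The representation constructed in the proof depends on the degrees of the equations of $N$, and these are unbounded for fixed $n$. We ask how large $\rdim_k(G/N)$ can be in terms of $n$ alone.

For permutation groups the corresponding growth is known to be exponential. Neumann \cite{Neu86} observed that a direct power of the dihedral group of order $8$ has a quotient whose minimal permutation degree is exponentially larger than its own. Holt and Walton \cite{HW02} proved that every quotient of a permutation group of degree $n$ has a faithful action of degree at most $c^{n-1}$, with $c$ absolute.

Neumann's example carries over to linear groups. If $E\le\GL_3(\bC)$ is extraspecial of order $27$, then $E^t\le\GL_{3t}(\bC)$ has an extraspecial quotient of order $3^{1+2t}$. With $n=3t$, this gives a finite group $G\le\GL_n(\bC)$ and a normal subgroup $N$ such that
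\begin{equation} \label{eq1a}
\rdim_{\bC}(G/N)=3^{n/3}.
\end{equation}
The upper bound of Holt and Walton does not transfer in this way, because the permutation degree of a finite subgroup of $\GL_n(\bC)$ is not bounded in terms of $n$.

Bounds for the representation dimension of quotients of finite groups were studied by Moret\'o \cite{Mor26}. By Jordan's theorem, a finite group $G\le\GL_n(\bC)$ has an abelian normal subgroup $A$ of index at most a number $J(n)$ depending only on $n$. Since $AN/N$ is generated by $n$ elements, induction from this subgroup gives
\begin{equation} \label{eq1b}
\rdim_{\bC}(G/N)\le nJ(n).
\end{equation}
Collins \cite{Col07} showed that the optimal value of $J(n)$ is $(n+1)!$ for $n\ge71$. To our knowledge, no bound of the form $\exp(o(n\log n))$ was known for general finite groups. In this paper we show that the true growth is exponential, both for finite groups and for arbitrary algebraic groups over $k$.

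The restriction on the characteristic is necessary. The unitriangular subgroup of $\GL_3(\bF_{p^f})$ has an extraspecial quotient of order $p^{1+2f}$. This quotient contains elements $x_1,y_1,\ldots,x_f,y_f$ such that $x_i$ commutes with $y_j$ exactly when $i\ne j$. In a faithful representation of dimension $m$ over any field, the centralizer algebras of the sets $\{x_1,\ldots,x_j\}$ decrease strictly with $j$, so $m^2\ge f$. Thus there is no bound at all in characteristic $p$, even for $n=3$.

\subsection{Main results} \label{Sub12}

Our main result is a uniform version of Chevalley's theorem.

\begin{theorem} \label{thm1a}
There is an absolute constant $C$ with the following property. If $k$ is a field of characteristic $0$, $G$ is a closed $k$-subgroup of $\GL_n$ and $N$ is a closed normal $k$-subgroup of $G$, then
$$
\rdim_k(G/N)\le C^n.
$$
\end{theorem}

In particular, $\rdim_k(G/N)\le C^{\rdim_k(G)}$ for every finite group $G$ and every normal subgroup $N$. By \eqref{eq1a}, this is best possible apart from the value of $C$. For example, if a Galois extension of number fields is cut out by an Artin representation of dimension $n$, then each Galois subextension is cut out by one of dimension at most $C^n$.

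We do not determine the optimal base of the exponential in general. For connected groups over an algebraically closed field, it is $2$.

\begin{theorem} \label{thm1b}
Suppose that $k$ is algebraically closed. If $G\le\GL_n$ is closed and connected and $N$ is a closed normal subgroup, then
$$
\rdim_k(G/N)\le n2^n+n^2.
$$
For even $n$, we have $\rdim_k(\SL_n/\mu_{n/2})\ge\binom{n}{n/2}$.
\end{theorem}

The factorial in \eqref{eq1b} comes from inducing across a large permutation group. We avoid this step by using an equivariant form of the following theorem.

\begin{theorem} \label{thm1c}
Let $Q$ be a quotient of a subgroup of the symmetric group $\Sym(r)$. Every class in $H^2(Q,\bC^\times)$ is afforded by a nonzero projective representation of dimension at most $16^r$.
\end{theorem}

The proof of Theorem \ref{thm1a} treats the layers of $G$ separately. For the unipotent radical we use translates of polynomial functions, which is the dual form of Birkhoff's construction \cite{Bir37}. Their span is bounded using the coefficients of the logarithm, in the spirit of Goldberg \cite{Gol56}. For the semisimple part we use minuscule weights and the highest weight theory of disconnected groups (see \cite{AHR20}). This leaves a finite extension of a torus, which we handle with Voronoi vectors, Clifford theory and induction on systems of blocks.

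The last step relies on the principle, due to Weisfeiler \cite{Wei84} and Collins \cite{Col07, Col08}, that alternating groups are the only source of factorial growth in Jordan's theorem. We prove the version we need in Proposition \ref{prop3d}. This is the only place where the classification of finite simple groups is used. Theorems \ref{thm1b} and \ref{thm1c} do not depend on it.

\section{Preliminaries} \label{Sec2}

We identify algebraic groups over $\ol k$ with their groups of points. The identity component of $G$ is denoted by $G^0$, and its character group by $X^*(G)$.

To descend representations from $\ol k$ to $k$, we keep track of semilinear symmetries. Let $V$ be a $\ol k$-vector space of dimension $n\ge1$. A \emph{pair of dimension $n$} is a pair $(\Gamma,G)$ in which $\Gamma$ is a group of semilinear bijections of $V$, and $G$ is a normal subgroup of $\Gamma$ which is a closed subgroup of $\GL(V)$. A \emph{$\Gamma$-subgroup} is a closed subgroup of $G$ which is normal in $\Gamma$.

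Write $\sigma_\gamma$ for the field automorphism attached to $\gamma\in\Gamma$. If $H$ is a $\Gamma$-subgroup and $\rho:H\to\GL_d(\ol k)$ is a representation, then so is
$$
{}^\gamma\rho(h):=\sigma_\gamma\bigl(\rho(\gamma^{-1}h\gamma)\bigr).
$$
This defines an action of $\Gamma$ on the isomorphism classes of representations of $H$, in which $H$ acts trivially. The action preserves dimensions and commutes with restriction and induction. We call $\rho$ \emph{$\Gamma$-stable} if its class is fixed. If $\Gamma=G$, every representation of $G$ is $\Gamma$-stable.

\begin{lemma} \label{lem2a}
Let $G$ be a closed $k$-subgroup of $\GL_n$ and $N$ be a closed normal $k$-subgroup. Let $\Gamma=G(\ol k)\rtimes\Gal(\ol k/k)$ act on $\ol k^n$. If $G(\ol k)$ has a $\Gamma$-stable representation of dimension $d$ with kernel $N(\ol k)$, then $\rdim_k(G/N)\le d^2$.
\end{lemma}

\begin{proof}
The matrix coefficients span a subspace of $\ol k[G/N]$ of dimension at most $d^2$, on which $G/N$ acts faithfully by right translation. This subspace depends only on the isomorphism class of the representation, so it is stable under $\Gal(\ol k/k)$. By Galois descent it is defined over $k$.
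\end{proof}

\subsection{The unipotent radical} \label{Sub21}

Let $U_n$ be the group of upper unitriangular $n\times n$ matrices over $\ol k$.

\begin{lemma} \label{lem2b}
The functions $u\mapsto(\log(gu))_{ij}$ on $U_n$, for $g\in U_n$ and $1\le i,j\le n$, span a space of dimension at most $n2^{n-1}$.
\end{lemma}

\begin{proof}
In noncommuting variables $x$ and $y$, write
$$
\log\bigl((1+x)(1+y)\bigr)=\sum_{q\ge1}\frac{(-1)^{q-1}}{q}(x+y+xy)^q=\sum_w c(w)\,w,
$$
where $w$ runs over the nonempty words. Two occurrences of $xy$ in a word cannot overlap. Hence, if $w$ has length $p$ and contains $s$ such occurrences, then
\begin{equation} \label{eq2a}
c(w)=\sum_{j=0}^{s}\binom{s}{j}\frac{(-1)^{p-j-1}}{p-j}.
\end{equation}
Every word has a unique expression
$$
w=x^{a_0}y^{b_1}x^{a_1}\cdots y^{b_t}x^{a_t}
$$
with $t\ge0$, in which all exponents other than $a_0$ and $a_t$ are positive. The number $s$ is determined by $t$ and $a_0$. By \eqref{eq2a}, once $t$ and $a_0,\ldots,a_t$ are fixed, $c(w)$ depends on $b_1,\ldots,b_t$ only through their sum.

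Now substitute $x=g-1$ and $y=u-1$. Positive powers of these matrices are strictly upper triangular, and words of length at least $n$ vanish. Expand the matrix products and collect the words with the same $t$, $a_0,\ldots,a_t$ and $b_1+\cdots+b_t$. We find that every entry of $\log(gu)$, as a function of $u$, is a linear combination of the functions
$$
f_{I,b}(u):=\sum_{\substack{b_1,\ldots,b_t\ge1\\ b_1+\cdots+b_t=b}}\ \prod_{j=1}^{t}(y^{b_j})_{i_{2j-1},\,i_{2j}}.
$$
Here $I=\{i_1<\cdots<i_{2t}\}$ is a subset of $\{1,\ldots,n\}$ of even size, $0\le b<n$, and $f_{\emptyset,0}=1$. There are $2^{n-1}$ choices for $I$ and $n$ choices for $b$.
\end{proof}

\begin{proposition} \label{prop2c}
Let $(\Gamma,G)$ be a pair of dimension $n$, $N$ be a $\Gamma$-subgroup and $U$ be the unipotent radical of $G$. Then $G$ has a $\Gamma$-stable representation of dimension at most $n2^{n-1}$ whose kernel meets $UN$ in $N$.
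\end{proposition}

\begin{proof}
Put $\ol G=G/N$. Its unipotent radical is $\ol U=UN/N$. By Mostow's theorem (\cite{Mos56}, \cite[Theorem VIII.4.3]{Hoc81}), we have $\ol G=\ol U\rtimes L$ for a closed subgroup $L$, and $L$ is unique up to conjugacy. The group $\ol G$ acts on the variety $\ol U$ by $(ul)\cdot x=ulxl^{-1}$.

Let $\cF\subset\ol k[\ol U]$ be the span of the left translates of the functions $\lambda\circ\log$, where $\lambda$ is a linear form on $\Lie\ol U$. Conjugation by $L$ permutes the functions $\lambda\circ\log$ and normalizes the group of left translations. Hence $\cF$ is a representation of $\ol G$. If $u\in\ol U$ acts trivially on $\cF$, then $\lambda(\log u)=0$ for all $\lambda$, so $u=1$.

Choose a basis of $V$ in which $U\le U_n$. The pullback of $\lambda\circ\log$ to $U$ is a linear combination of the entries of the matrix logarithm. Therefore Lemma \ref{lem2b} gives $\dim\cF\le n2^{n-1}$.

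Replacing $L$ by a conjugate twists $\cF$ by an inner automorphism. Thus the isomorphism class of $\cF$ depends only on $\ol G$, and it is $\Gamma$-stable by transport of structure.
\end{proof}

\subsection{Pinnings and minuscule weights} \label{Sub22}

Let $D$ be a connected semisimple group. A \emph{pinning} of $D$ consists of a Borel subgroup, a maximal torus in it, and a nonzero vector in each simple root space. The group $D$ acts transitively on its pinnings, with stabilizer $Z(D)$.

For each $\chi\in X^*(Z(D))$, there is a unique dominant weight $\lambda_\chi$ which restricts to $\chi$ and is zero or minuscule on every simple factor. It is a weight of every irreducible representation with central character $\chi$; see \cite[Chapter VIII, Sections 7.2 and 7.3]{Bou05}. Let $V_\chi$ be the irreducible representation of highest weight $\lambda_\chi$. The minuscule representations have the following dimensions:
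$$
A_\ell:\ \binom{\ell+1}{j},\qquad B_\ell:\ 2^\ell,\qquad C_\ell:\ 2\ell,\qquad D_\ell:\ 2\ell\text{ or }2^{\ell-1},\qquad E_6:\ 27,\qquad E_7:\ 56.
$$
It follows that
\begin{equation} \label{eq2b}
\dim V_\chi\le2^{\operatorname{rank}D}.
\end{equation}

\begin{proposition} \label{prop2d}
Let $(\Gamma,R)$ be a pair of dimension $n$ with $R^0$ reductive, and let $N$ be a $\Gamma$-subgroup. Let $\Gamma_1$ and $R_1$ be the stabilizers in $\Gamma$ and $R$ of a pinning of $D=[R^0,R^0]$. Then $R_1\cap R^0=Z(R^0)$. If $R_1$ has a $\Gamma_1$-stable representation $W$ with kernel $N\cap R_1$, then $R$ has a $\Gamma$-stable representation with kernel $N$ and dimension at most $2^{n-1}\dim W+n^2$.
\end{proposition}

\begin{proof}
We have $\Gamma=D\Gamma_1$, $R=DR_1$ and $D\cap R_1=Z(D)$. The first assertion follows because $R^0=Z(R^0)D$.

Denote images in $R/N$ by a bar, so that $W$ is a faithful representation of $\ol R_1$. The map $D\to\ol D$ kills some simple factors and is a central isogeny on the product of the others. Hence the pinning induces a pinning of $\ol D$, and $Z(D)$ maps onto $Z:=Z(\ol D)$. Consequently, $\ol R=\ol D\,\ol R_1$, $\ol D\cap\ol R_1=Z$, and $\ol R_1$ is the full stabilizer in $\ol R$ of the induced pinning.

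For $\chi\in X^*(Z)$, let $W_\chi$ be the $\chi$-eigenspace of $W$. Let $V_\chi$ be the representation of $\ol D$ defined above, and choose a highest weight vector $v_\chi\in V_\chi$. An element $r\in\ol R_1$ sends $W_\chi$ to $W_{r\chi}$ and, by uniqueness, sends $\lambda_\chi$ to $\lambda_{r\chi}$. There is therefore a unique linear isomorphism $\tau_r:V_\chi\to V_{r\chi}$ such that
$$
\tau_r(dv_\chi)=(rdr^{-1})v_{r\chi}\qquad(d\in\ol D).
$$
These maps satisfy $\tau_{rr'}=\tau_r\tau_{r'}$. They depend only on the image of $r$ in the finite group of automorphisms of $\ol D$ preserving the pinning. In particular, $\tau_z$ is the identity for $z\in Z$.

Define
$$
\widetilde W:=\bigoplus_{\chi}V_\chi\otimes W_\chi.
$$
Let $\ol D$ act on the first factors, and let $r\in\ol R_1$ act by $\tau_r\otimes r$. This is a representation of $\ol D\rtimes\ol R_1$. An element $z\in Z$ acts on $V_\chi\otimes W_\chi$ by $\chi(z)$, whether it is viewed in $\ol D$ or in $\ol R_1$. Hence $\widetilde W$ is a representation of $\ol R$. Since $D\le\SL(V)$ has rank at most $n-1$, \eqref{eq2b} gives $\dim\widetilde W\le2^{n-1}\dim W$.

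Rescaling the vectors $v_\chi$ does not change the isomorphism class of $\widetilde W$. This class thus depends only on the pinning and on the class of $W$, so it is fixed by $\Gamma_1$. Since $\Gamma=D\Gamma_1$, it is $\Gamma$-stable. The adjoint representation on $\Lie\ol D$ is also $\Gamma$-stable, and has dimension at most $n^2$.

Finally, suppose that $r\in\ol R$ acts trivially on $\widetilde W\oplus\Lie\ol D$. Then $r$ centralizes $\ol D$, so $r\in\ol R_1$. The $\ol R_1$-subrepresentation $\bigoplus_\chi v_\chi\otimes W_\chi$ is isomorphic to $W$, so $r=1$.
\end{proof}

Combining the two constructions reduces the problem to finite extensions of tori.

\begin{proposition} \label{prop2e}
Let $(\Gamma,G)$ be a pair of dimension $n$ and $N$ be a $\Gamma$-subgroup. There are a pair $(\Gamma_1,G_1)$ of dimension $n$ and a $\Gamma_1$-subgroup $N_1$ with the following properties.
\begin{enumerate}
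\item $G_1^0$ is a torus. If $G$ is connected and $\Gamma=G$, then $\Gamma_1=G_1$ and this group is diagonalizable.
\item If $G_1$ has a $\Gamma_1$-stable representation of dimension $d$ with kernel $N_1$, then $G$ has a $\Gamma$-stable representation with kernel $N$ and dimension at most $2^{n-1}(d+n)+n^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U$ be the unipotent radical of $G$. Define a $\Gamma$-invariant filtration of $V$ by $V_0=0$ and $V_i/V_{i-1}=(V/V_{i-1})^U$. The kernel of $G$ on $\bigoplus_iV_i/V_{i-1}$ is a normal unipotent subgroup containing $U$. Unipotent groups are connected in characteristic $0$, so this kernel is $U$.

The images of $\Gamma$ and $G$ on the graded space therefore form a pair $(\Gamma',R)$ of dimension $n$ with $R\cong G/U$. Apply Proposition \ref{prop2d} to this pair and the image $N'$ of $N$. Let $\Gamma_1$ and $G_1:=R_1$ be the resulting stabilizers, and put $N_1=N'\cap R_1$. Then (1) holds. In the situation of (2), we obtain a $\Gamma$-stable representation of $G$ with kernel $UN$ and dimension at most $2^{n-1}d+n^2$. Its direct sum with the representation in Proposition \ref{prop2c} has kernel $N$.
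\end{proof}

\section{The general upper bound} \label{Sec3}

The connected case is now immediate.

\begin{proof}[Proof of Theorem \ref{thm1b}]
Apply Proposition \ref{prop2e} with $\Gamma=G$. Since $G_1$ is a diagonalizable subgroup of $\GL_n$, the group $X^*(G_1)$ is generated by $n$ elements, and so is its subgroup $X^*(G_1/N_1)$. We may therefore take $d=n$, which gives the upper bound.

A faithful representation of $\SL_n/\mu_{n/2}$ has an irreducible constituent on which $\mu_n$ acts by $\zeta\mapsto\zeta^{n/2}$. The minuscule weight with this central character is the highest weight of $\bigwedge^{n/2}k^n$. Its Weyl orbit has $\binom{n}{n/2}$ elements, and all of them are weights of that constituent.
\end{proof}

From here through Proposition \ref{prop3f}, $(\Gamma,G)$ is a pair of dimension $n$ such that $G^0$ is a torus. All representations of closed subgroups of $G$ are then semisimple. Every subgroup of finite index in $G$ contains the divisible group $G^0$, and hence is closed.

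If $\Gamma$ acts on a finite set $\Delta$, we write $G_{(\Delta)}$ for the kernel of the action of $G$. We say that a representation $W'$ of a group \emph{covers} a representation $W$ of a subgroup $H$ if $W'|_H$ and $W$ have the same irreducible constituents, ignoring multiplicities. In this case $H\cap\ker W'=\ker W$.

\begin{lemma} \label{lem3a}
Let $\Gamma$ act on a set $\Delta$ of size $r$, and let $H$ be a $\Gamma$-subgroup containing $G_{(\Delta)}$. There are $\Gamma$-subgroups $H\le H_0\le H_1$ and a $\Gamma$-set $\cB$ such that:
\begin{enumerate}
\item $|\cB|\le r/2$ and $G_{(\cB)}\le H_1$;
\item $H_0/H\cong\prod_i\Alt(b_i)$, where each $b_i\ge8$ and $m:=\sum_ib_i\le r$ (the product may be empty);
\item $2^{3m/2}[H_1:H_0]\le4^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Discard the fixed points of $\Gamma$. In each remaining orbit, choose a block which is minimal among the blocks of size at least $2$, allowing the whole orbit. Let $\cB$ be the set of all translates of these blocks. Then $|\cB|\le r/2$, and the stabilizer in $\Gamma$ of each $B\in\cB$ induces a primitive group $P_B$ on $B$.

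Call $B$ \emph{large} if $|B|\ge8$ and $P_B\ge\Alt(B)$. Praeger and Saxl \cite{PS80} proved that a primitive group of degree $b$ not containing $\Alt(b)$ has order less than $4^b$. Since $b!\le4^b$ for $b\le7$, we have $|P_B|\le4^{|B|}$ whenever $B$ is not large.

Let $K=G_{(\cB)}$. Let $K_0$ consist of the elements of $K$ which act evenly on every large block and trivially on every other block. Both groups are normal in $\Gamma$. Put $H_0=HK_0$ and $H_1=HK$, so that (1) holds.

For a large block $B$, the group induced by $K_0$ on $B$ is normal in $P_B$, so it is trivial or equal to $\Alt(B)$. A subdirect product of finitely many nonabelian simple groups is isomorphic to the direct product of some of them, and the same is true of its quotients. Since $H_0/H$ is a quotient of $K_0/G_{(\Delta)}$, it is isomorphic to the product of the groups $\Alt(B)$ over some set of large blocks. This proves (2). Finally,
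\[
2^{3m/2}[H_1:H_0]\le2^{3m/2}[K:K_0]\le\prod_{B\text{ large}}2^{3|B|/2+1}\prod_{B\text{ not large}}4^{|B|}\le4^r.\qedhere
\]
\end{proof}

\begin{proposition} \label{prop3b}
Let $\Gamma$ act on a set $\Delta$ of size $r$, and let $H$ be a $\Gamma$-subgroup containing $G_{(\Delta)}$. Every $\Gamma$-stable representation $W$ of $H$ is covered by a $\Gamma$-stable representation of $G$ of dimension at most $16^r\dim W$.
\end{proposition}

\begin{proof}
We argue by induction on $r$, for all pairs at once. If $r=0$, then $H=G$ and there is nothing to prove. Let $r\ge1$.

We first reduce to the case where $W$ is irreducible. We may assume that $W$ is the sum, with multiplicity one, of the $\Gamma$-orbit of an irreducible representation $\theta$. Let $\Gamma_\theta$ be the stabilizer of the class of $\theta$, and put $G_\theta=G\cap\Gamma_\theta$. Then $H\le G_\theta$, and $\dim W=[\Gamma:\Gamma_\theta]\dim\theta$. Suppose that the proposition holds for the pair $(\Gamma_\theta,G_\theta)$ and the representation $\theta$, and let $W_\theta$ be the resulting representation of $G_\theta$. The class of $\Ind_{G_\theta}^GW_\theta$ is fixed by $G\Gamma_\theta$. Hence
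$$
\bigoplus_{\gamma\in\Gamma/G\Gamma_\theta}{}^\gamma\bigl(\Ind_{G_\theta}^GW_\theta\bigr)
$$
is $\Gamma$-stable. It covers $W$, and its dimension is
$$
[\Gamma:G\Gamma_\theta][G:G_\theta]\dim W_\theta=[\Gamma:\Gamma_\theta]\dim W_\theta\le16^r\dim W.
$$

Now assume that $W=\theta$ is irreducible. Apply Lemma \ref{lem3a}, and write $S=H_0/H\cong\prod_i\Alt(b_i)$. By Clifford theory \cite{Cli37}, there is a class $\alpha\in H^2(S,\ol k^\times)$ such that the irreducible representations of $H_0$ covering $\theta$ correspond bijectively to the simple modules over a twisted group algebra of $S$ of class $\alpha$. A module of dimension $e$ corresponds to a representation of dimension $e\dim\theta$. The number of simple modules is at most the number of conjugacy classes of $S$. An integer $b\ge1$ has at most $2^{b-1}$ partitions, so $\Alt(b)$ has at most $2^b$ classes and $S$ has at most $2^m$.

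The factors of $S$ are perfect, so $H^2(S,\ol k^\times)=\prod_iH^2(\Alt(b_i),\ol k^\times)$. By Schur \cite{Sch11}, the group $H^2(\Alt(b),\ol k^\times)$ has order $2$ for $b\ge8$. Its nontrivial class is afforded by the restriction of the projective spin representation of $\mathrm{SO}_b$, of dimension $2^{\lfloor b/2\rfloor}$. Taking tensor products, we see that the twisted group algebra has a simple module of dimension at most $2^{m/2}$.

Let $W_0$ be the sum, with multiplicity one, of all irreducible representations of $H_0$ which cover $\theta$ and have dimension at most $2^{m/2}\dim\theta$. It is nonzero and $\Gamma$-stable, and $\dim W_0\le2^{3m/2}\dim\theta$. The representation $W_1=\Ind_{H_0}^{H_1}W_0$ is $\Gamma$-stable and covers $\theta$. Lemma \ref{lem3a}(3) gives $\dim W_1\le4^r\dim\theta$.

Apply the induction hypothesis to $\cB$, $H_1$ and $W_1$. We obtain a $\Gamma$-stable representation of $G$ which covers $\theta$ and has dimension at most $16^{r/2}\cdot4^r\dim\theta=16^r\dim\theta$.
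\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1c}]
Write $Q=P/M$ with $P\le\Sym(r)$. The given class comes from a finite central extension $1\to Z\to\widetilde Q\to Q\to1$ and a character $\theta$ of $Z$. The finite group $G=\widetilde Q\times_QP$ acts on $\{1,\ldots,r\}$ through $P$. The kernel of this action lies in $H=\ker(G\to Q)=Z\times M$. Extend $\theta$ to $H$ by making it trivial on $M$. This character is $G$-stable.

Embed $G$ in a general linear group and apply Proposition \ref{prop3b} with $\Gamma=G$. We obtain a nonzero representation of dimension at most $16^r$ on which $H$ acts by $\theta$. It factors through $G/M=\widetilde Q$ and gives the required projective representation of $Q$.
\end{proof}

\begin{lemma} \label{lem3c}
Let $\Gamma$ act on a set $\Delta$ of size $r$, and let $H$ be a $\Gamma$-subgroup containing $G_{(\Delta)}$. Then $G$ has a $\Gamma$-stable representation with kernel $H$ and dimension at most $64^r$.
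\end{lemma}

\begin{proof}
For $r=0$, take the trivial representation. Let $r\ge1$ and apply Lemma \ref{lem3a}. Consider the sum of the trivial representation of $H_0/H$ and the natural permutation representations of its alternating factors. It is faithful, is defined over $\bQ$, and has dimension at most $r+1$. Its class is fixed by every automorphism of $H_0/H$, because $\Aut(\Alt(b))=\Sym(b)$ for $b\ge8$. Hence it is $\Gamma$-stable.

Inducing it to $H_1$ gives a $\Gamma$-stable representation with kernel $H$ and dimension at most $(r+1)4^r$. By Proposition \ref{prop3b}, applied to $\cB$, this is covered by a $\Gamma$-stable representation $W'$ of $G$ of dimension at most $(r+1)16^r$. Thus $H_1\cap\ker W'=H$.

By induction on $r$, there is also a $\Gamma$-stable representation $W''$ of $G$ with kernel $H_1$ and dimension at most $64^{r/2}$. The sum $W'\oplus W''$ has kernel $H$ and dimension at most $32^r+8^r\le64^r$.
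\end{proof}

We next find a small set $\Delta$ to which these results can be applied. We need one consequence of the classification of finite simple groups. Let $S$ be a nonabelian finite simple group which is not alternating of degree at least $8$. If $S$ has a nontrivial projective representation of dimension $d$ in characteristic $0$, then
\begin{equation} \label{eq3a}
\log|S|\ll(\log d)^2.
\end{equation}
Indeed, with finitely many exceptions $S$ is of Lie type, say of rank $\ell$ over $\bF_q$. Then $\log|S|\ll\ell^2\log q$, while the bounds of Landazuri and Seitz \cite{LS74} give $\log d\gg\ell\log q$. Since $S$ has a generating set of size at most $\log_2|S|$, \eqref{eq3a} implies that
\begin{equation} \label{eq3b}
\log|\Aut(S)|\ll(\log d)^4.
\end{equation}

\begin{proposition} \label{prop3d}
There are a $\Gamma$-set $\Delta$ with $|\Delta|\le5n$ and a diagonalizable $\Gamma$-subgroup $A\le G_{(\Delta)}$ such that $[G_{(\Delta)}:A]\le c_1^n$, where $c_1$ is an absolute constant.
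\end{proposition}

\begin{proof}
Choose a decomposition $V=\bigoplus_{\omega\in\Omega}V_\omega$ into nonzero subspaces permuted by $\Gamma$, with $|\Omega|$ as large as possible. Let $\Gamma_\omega$ be the stabilizer of $V_\omega$. If a finite subgroup or a torus in $\GL(V_\omega)$ is normalized by $\Gamma_\omega$, then it acts isotypically on $V_\omega$. Otherwise its isotypic components and their $\Gamma$-translates would refine the decomposition.

Let $K=G_{(\Omega)}$, and let $A$ consist of the elements of $K$ which act by a scalar on every $V_\omega$. This is a diagonalizable $\Gamma$-subgroup, and it contains $G^0$ by the preceding paragraph. The image of $K$ in $\PGL(V_\omega)$ is therefore finite. Let $L_\omega$ be its preimage in $\SL(V_\omega)$, and let $Z_\omega$ be the group of scalars in $L_\omega$. Conjugation by $\gamma\in\Gamma$ carries $L_\omega$ to $L_{\gamma\omega}$, and
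\begin{equation} \label{eq3c}
K/A\hookrightarrow\prod_{\omega\in\Omega}L_\omega/Z_\omega.
\end{equation}

Fix $\omega$, and write $L=L_\omega$, $Z=Z_\omega$ and $d=\dim V_\omega$, so that $|Z|=d$. Every characteristic subgroup of $L$ acts isotypically. In particular, every abelian characteristic subgroup lies in $Z$. Let $F$ be the Fitting subgroup of $L$, and let $E=E_1\cdots E_s$ be the central product of its components, that is, its quasisimple subnormal subgroups. The generalized Fitting subgroup $FE$ contains its own centralizer \cite[Section 31]{Asc00}, so
\begin{equation} \label{eq3d}
C_L(FE)=Z(FE)=Z.
\end{equation}

We first bound $F$. If $F$ had nilpotency class at least $3$, the next-to-last nontrivial term of its lower central series would be abelian, characteristic and noncentral. Hence $[F,F]\le Z(F)=Z$. Every $x\in F\setminus Z$ is then conjugate to $\zeta x$ for some scalar $\zeta\ne1$, so it has trace $0$. The character of $F$ on $V_\omega$ thus has inner product $d^2/[F:Z]$ with itself, and $[F:Z]\le d^2$. It follows that $|F|\le d^3$ and that $F$ is generated by $Z$ and at most $2\log_2d$ further elements. As $L$ centralizes $Z$, it induces at most $d^{6\log_2d}$ automorphisms of $F$.

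Next, $V_\omega|_E$ is a multiple of an irreducible representation $Y_1\otimes\cdots\otimes Y_s$, where $Y_i$ is an irreducible representation of $E_i$. Each $Y_i$ is faithful, so $d_i:=\dim Y_i\ge2$. From $\prod_id_i\le d$ we get $s\le\log_2d$ and $\sum_id_i\le d$.

Put $S_i=E_i/Z(E_i)$, and let $I$ be the set of indices for which $S_i\cong\Alt(m_i)$ with $m_i\ge8$. For $i\in I$, the center of $E_i$ has order at most $2$, so $E_i$ contains $(\bZ/3\bZ)^{\lfloor m_i/3\rfloor}$. This subgroup acts faithfully on $Y_i$, which gives $m_i\le3d_i+2\le4d_i$. The subgroups of index $m_i$ in $S_i$ are the $m_i$ point stabilizers, and $\Aut(S_i)$ permutes them faithfully. Let $\Delta_\omega$ be the disjoint union of these sets of subgroups over $i\in I$. Then $|\Delta_\omega|\le4d$.

Let $L_\omega^\circ$ be the kernel of the action of $L$ on $\Delta_\omega$. It normalizes $E_i$ and acts trivially on $S_i$ for every $i\in I$. Since $E$ is perfect, an automorphism of $E$ is determined by its effect on $E/Z(E)=\prod_iS_i$. By \eqref{eq3d} and \eqref{eq3b},
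\begin{equation} \label{eq3e}
[L_\omega^\circ:Z_\omega]\le d^{6\log_2d}\,s!\prod_{i\notin I}|\Aut(S_i)|\le\exp\bigl(O((\log2d)^5)\bigr)\le c_1^d
\end{equation}
for an absolute constant $c_1$.

The set $\Delta_\omega$ depends only on the abstract group $L_\omega$, so $\Gamma$ acts on $\Delta:=\Omega\sqcup\bigsqcup_\omega\Delta_\omega$. We have $|\Delta|\le5n$ and $A\le G_{(\Delta)}\le K$. The map \eqref{eq3c} embeds $G_{(\Delta)}/A$ in $\prod_\omega L_\omega^\circ/Z_\omega$, and \eqref{eq3e} gives the required bound.
\end{proof}

For the diagonalizable subgroup we use a classical observation of Voronoi \cite{Vor08}, whose short proof we include.

\begin{lemma} \label{lem3e}
Every subgroup $M\le\bZ^r$ has a generating set of size at most $2^{r+1}-2$ which is invariant under all coordinate permutations preserving $M$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of nonzero $v\in M$ such that $\pm v$ are the only vectors of least Euclidean length in $v+2M$. This set has the required invariance. It contains at most two vectors from each nonzero class in $M/2M$, and none from $2M$.

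Suppose that $v\in M$ is nonzero and does not lie in $\Sigma$. Then there is $w\in v+2M$ with $w\ne\pm v$ and $\|w\|\le\|v\|$. The vectors $a=(v+w)/2$ and $b=(v-w)/2$ are nonzero elements of $M$ with $v=a+b$ and $\|a\|^2+\|b\|^2\le\|v\|^2$. Induction on $\|v\|^2$ shows that $\Sigma$ generates $M$.
\end{proof}

\begin{proposition} \label{prop3f}
For every $\Gamma$-subgroup $N$, the group $G$ has a $\Gamma$-stable representation with kernel $N$ and dimension at most $c_2^n$, where $c_2$ is an absolute constant.
\end{proposition}

\begin{proof}
Choose $A$ and $\Delta$ as in Proposition \ref{prop3d}. The set $\Phi$ of weights of $A$ on $V$ has at most $n$ elements, is permuted by $\Gamma$, and generates $X^*(A)$. Apply Lemma \ref{lem3e} to the preimage of $X^*(A/(A\cap N))$ under the equivariant surjection $\bZ^\Phi\to X^*(A)$, and adjoin the trivial character to the image of the resulting set. This gives a nonempty $\Gamma$-invariant set of at most $2^{n+1}$ characters generating
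$$
X^*(A/(A\cap N))=X^*(AN/N).
$$
Their direct sum is a $\Gamma$-stable representation $W_0$ of $AN$ with kernel $N$.

Put $H=G_{(\Delta)}N$. Since $[H:AN]\le c_1^n$, the $\Gamma$-stable representation $\Ind_{AN}^HW_0$ has dimension at most $2^{n+1}c_1^n$. Its kernel is $N$. By Proposition \ref{prop3b}, it is covered by a $\Gamma$-stable representation $W'$ of $G$ with
$$
H\cap\ker W'=N\quad\text{and}\quad\dim W'\le16^{5n}\,2^{n+1}c_1^n.
$$
By Lemma \ref{lem3c}, $G$ has a $\Gamma$-stable representation $W''$ with kernel $H$ and dimension at most $64^{5n}$. The representation $W'\oplus W''$ has the required properties.
\end{proof}

It remains to assemble these results and descend to $k$.

\begin{proof}[Proof of Theorem \ref{thm1a}]
Let $\Gamma=G(\ol k)\rtimes\Gal(\ol k/k)$ act on $\ol k^n$. Then $(\Gamma,G(\ol k))$ is a pair of dimension $n$, and $N(\ol k)$ is a $\Gamma$-subgroup. Let $(\Gamma_1,G_1)$ and $N_1$ be given by Proposition \ref{prop2e}. Since $G_1^0$ is a torus, Proposition \ref{prop3f} provides a $\Gamma_1$-stable representation of $G_1$ with kernel $N_1$ and dimension at most $c_2^n$. By Proposition \ref{prop2e}(2) and Lemma \ref{lem2a},
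$$
\rdim_k(G/N)\le\bigl(2^{n-1}(c_2^n+n)+n^2\bigr)^2\le C^n
$$
for an absolute constant $C$.
\end{proof}

\begin{thebibliography}{AHR20}

\bibitem[AHR20]{AHR20} P. N. Achar, W. Hardesty and S. Riche, Representation theory of disconnected reductive groups, Doc. Math. 25 (2020), 2149--2177.

\bibitem[Asc00]{Asc00} M. Aschbacher, Finite group theory, 2nd ed., Cambridge University Press, 2000.

\bibitem[Bir37]{Bir37} G. Birkhoff, Representability of Lie algebras and Lie groups by matrices, Ann. of Math. 38 (1937), 526--532.

\bibitem[Bor91]{Bor91} A. Borel, Linear algebraic groups, 2nd ed., Springer, 1991.

\bibitem[Bou05]{Bou05} N. Bourbaki, Lie groups and Lie algebras, Chapters 7--9, Springer, 2005.

\bibitem[Cli37]{Cli37} A. H. Clifford, Representations induced in an invariant subgroup, Ann. of Math. 38 (1937), 533--550.

\bibitem[Col07]{Col07} M. J. Collins, On Jordan's theorem for complex linear groups, J. Group Theory 10 (2007), 411--423.

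\bibitem[Col08]{Col08} M. J. Collins, Bounds for finite primitive complex linear groups, J. Algebra 319 (2008), 759--776.

\bibitem[Gol56]{Gol56} K. Goldberg, The formal power series for $\log e^xe^y$, Duke Math. J. 23 (1956), 13--21.

\bibitem[Hoc81]{Hoc81} G. P. Hochschild, Basic theory of algebraic groups and Lie algebras, Springer, 1981.

\bibitem[HW02]{HW02} D. F. Holt and J. Walton, Representing the quotient groups of a finite permutation group, J. Algebra 248 (2002), 307--333.

\bibitem[LS74]{LS74} V. Landazuri and G. M. Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, J. Algebra 32 (1974), 418--443.

\bibitem[Mor26]{Mor26} A. Moret\'o, On the minimal dimension of a faithful linear representation of a finite group, Algebra Number Theory 20 (2026), no. 2, doi:10.2140/ant.2026.20.219.

\bibitem[Mos56]{Mos56} G. D. Mostow, Fully reducible subgroups of algebraic groups, Amer. J. Math. 78 (1956), 200--221.

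\bibitem[Neu86]{Neu86} P. M. Neumann, Some algorithms for computing with finite permutation groups, in Proceedings of Groups--St Andrews 1985, London Math. Soc. Lecture Note Ser. 121, Cambridge University Press, 1986, 59--92.

\bibitem[PS80]{PS80} C. E. Praeger and J. Saxl, On the orders of primitive permutation groups, Bull. London Math. Soc. 12 (1980), 303--307.

\bibitem[Sch11]{Sch11} I. Schur, \"Uber die Darstellung der symmetrischen und der alternierenden Gruppe durch gebrochene lineare Substitutionen, J. Reine Angew. Math. 139 (1911), 155--250.

\bibitem[Vor08]{Vor08} G. Voronoi, Nouvelles applications des param\`etres continus \`a la th\'eorie des formes quadratiques. Deuxi\`eme m\'emoire, J. Reine Angew. Math. 134 (1908), 198--287.

\bibitem[Wei84]{Wei84} B. Weisfeiler, Post-classification version of Jordan's theorem on finite linear groups, Proc. Nat. Acad. Sci. U.S.A. 81 (1984), 5278--5279.

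\end{thebibliography}

\end{document}
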